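\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\One}{\mathbf 1}
\newcommand{\MC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}

\title[Hydrodynamic limit of noncooperative lattice gases]{Hydrodynamic limit and relaxation time of noncooperative kinetically constrained lattice gases}
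\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every noncooperative kinetically constrained lattice gas, in any dimension, has a diffusive hydrodynamic limit. The initial profile may be any measurable function, the dynamics is not perturbed, and no gradient condition is assumed. We also prove that the relaxation time on a torus is diffusive if all ergodic configurations contain a mobile cluster, and that this hypothesis cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

A kinetically constrained lattice gas is a caricature of a dense liquid near its glass transition (see \cite{HT} for a survey). Particles hop between neighboring sites of $\Z^d$, but a hop is permitted only if enough sites nearby are empty. A permitted hop can always be undone, so equilibrium is a product measure, with a density $q$ of vacancies.

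The simplest example is due to Bertini and Toninelli \cite{BT}: on $\Z$, the contents of $x$ and $x+1$ may be exchanged if $x-1$ or $x+2$ is empty. A lone vacancy is stuck, while two adjacent vacancies can travel through any environment and rearrange it on their way. Such a group is a \emph{mobile cluster}, and models that have one are \emph{noncooperative}. Shapira \cite{Sh} studied this class as a whole. He proved, among other results, that the diffusion coefficient $D$ is positive and that the relaxation time of a box with reservoirs is diffusive. More recently he obtained sharper bounds on $D$ in the example above \cite{ShT}, and a classification of one dimensional models \cite{ShU}.

The positivity of $D$ suggests that the density of vacancies evolves, in the diffusive scale, according to
\begin{equation}\label{eq:pde}
\partial_tu=\dv\big(D(u)\nabla u\big).
\end{equation}
It is conjectured in \cite[Section 8]{Sh} that this is so for all noncooperative models. Our main result, Theorem \ref{thm:hydro}, proves the conjecture. If the system starts in local equilibrium with an arbitrary measurable profile, then at any later time it is in local equilibrium, and the profile is the unique solution of \eqref{eq:pde}. Some assumption beyond the initial density is needed, since there are blocked configurations with nonconstant profiles.

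For rates bounded away from zero, hydrodynamic limits follow from the methods of \cite{GPV,V,Q,FUY}; see also \cite{KL,FGW}. For constrained rates much less was known. Gon\c calves, Landim and Toninelli \cite{GLT} treated a family of gradient models, either with a smooth profile bounded away from $0$ and $1$, or after adding unconstrained jumps. Unconstrained jumps are also added in \cite{ShKA}. For the one dimensional models of \cite{GLT}, a limit with vanishing profiles was announced in \cite{BCSS}, but the current version of that preprint reports a missing step. Theorem \ref{thm:hydro} covers this case. It also covers the Bertini--Toninelli model, which is not gradient, and for which the limit was open.

There are two difficulties. The first is that Varadhan's description of closed forms, on which the nongradient method rests, uses all exchanges. We prove it using only the permitted ones. The second is that part of the system could \emph{freeze}, that is, keep its vacancies but lose its mobile clusters. The usual replacement lemmas say nothing about such a region. We show that a region with mobile clusters has the entropy of local equilibrium. Freezing would lower this entropy, and a local form of the second law shows that it happens at rate zero.

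We also study the relaxation time of a closed system. A diffusive bound was proved for the Bertini--Toninelli model in \cite{Nag}. In \cite[Theorem 5.6]{Sh} it was extended to one dimensional models whose ergodic configurations all contain a mobile cluster. It is asked there whether the bound holds in higher dimension, and whether the hypothesis can be dropped. Working on the torus, rather than in a box with occupied boundary, we answer both questions. Under the hypothesis, the relaxation time is at most $Cq^{-n}L^2$ in every dimension, where $n$ is the size of a mobile cluster (Theorem \ref{thm:gap}). Without it, every power of $L$ is exceeded by some two dimensional model (Theorem \ref{thm:slow}).

\subsection{Structure of the paper}
Section \ref{sec:model} defines the models. In Section \ref{sec:moves} we use mobile clusters to compare the dynamics with exchanges on the complete graph, as in \cite{GLT,Sh}. Section \ref{sec:gap} treats the relaxation time. Section \ref{sec:forms} describes the closed forms, and Section \ref{sec:pde} proves uniqueness for \eqref{eq:pde}. The hydrodynamic limit is proved in Section \ref{sec:hydro}. We end with some questions.

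\section{The model}\label{sec:model}

\subsection{Notation}
\begin{itemize}
\item Distances are in the supremum norm. We write $\T_N=(\Z/N\Z)^d$ and $\T=(\R/\Z)^d$. Edges $b$ are unordered pairs of neighbors, and $\bar e_\alpha=\{0,e_\alpha\}$.
\item Configurations $\eta$ take values in $\{0,1\}$, and \emph{$\eta(x)=1$ means that $x$ is empty}. This is the opposite of the convention in \cite{Sh}.
\item Permutations act by $(\sigma\eta)(\sigma x)=\eta(x)$. We write $\eta^{y,z}$ for the result of transposing $y$ and $z$, and $\nabla_{y,z}g(\eta)=g(\eta^{y,z})-g(\eta)$. For an edge we write $\eta^b$ and $\nabla_b$. Translations act by $\tau_xg(\eta)=g(\eta(x+\cdot))$.
\item $\mu_q$ is the Bernoulli product measure with parameter $q$, $\nu=\mu_{1/2}$, and $\chi(q)=q(1-q)$.
\item $q_\Lambda$ is the mean of $\eta$ over $\Lambda$. The $\sigma$-field $\cF_\Lambda$ is generated by the sites of $\Lambda$, and $\cG_\Lambda$ by $q_\Lambda$ and the sites outside $\Lambda$.
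\item $h(q|p)=q\log\frac qp+(1-q)\log\frac{1-q}{1-p}$, $h(q)=h(q|\frac12)$, and $\omega(q)=\log2-h(q)$.
\item Constants $C,c>0$ depend on the model and on the chosen mobile clusters. Other dependencies are indicated by subscripts or stated.
\end{itemize}

\subsection{Kinetically constrained lattice gases}
The generator is
\[
\mathcal Lg=\sum_bc_b\,\nabla_bg .
\]
The rates $c_b(\eta)$ are translation covariant, have finite range, take values in $\{0\}\cup[1,c_{\max}]$, and do not depend on the two sites of $b$. In \cite{Sh} they are also required to be monotone in $\eta$ and to vanish somewhere. We will not use these two properties. We write $c_\alpha=c_{\bar e_\alpha}$.

\subsection{Examples}
\begin{example}\label{ex:BT}
In the Bertini--Toninelli model $d=1$ and $c_{\{x,x+1\}}=\max(\eta(x-1),\eta(x+2))$. Replacing the maximum by the sum gives a gradient model of \cite{GLT}.
\end{example}

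\begin{example}\label{ex:slow}
Let $d=2$, $m\ge2$ and $R=10m$. Set $c_b=1$ if one of the following holds, and $c_b=0$ otherwise:
\begin{enumerate}
\item[(a)] $b=\{x,x+e_1\}$, and $x-e_1$ or $x+2e_1$ is empty;
\item[(b)] at least $2m-1$ sites outside $b$, within distance $R$ of $b$, are empty.
\end{enumerate}
These rates satisfy all the assumptions of \cite{Sh}.
\end{example}

\section{Multistep moves}\label{sec:moves}

We only need the moves called deterministic in \cite{Sh}. A \emph{move} is a finite sequence of edges $\gamma=(b_1,\dots,b_k)$. Let $\sigma_i$ be the permutation obtained by performing the first $i$ transpositions. We say that $\gamma$ \emph{realizes} $\sigma_\gamma=\sigma_k$, and that it is \emph{legal} for $\eta$ if $c_{b_i}(\sigma_{i-1}\eta)>0$ for all $i$. In this case the reversed move is legal for $\sigma_\gamma\eta$. If $\pi$ is invariant under permutations of the sites, Cauchy--Schwarz gives
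\begin{equation}\label{eq:path}
\pi\big[\One_{\gamma\text{ legal}}\,(g\circ\sigma_\gamma-g)^2\big]\le k\sum_{i=1}^k\pi\big[c_{b_i}(\nabla_{b_i}g)^2\big].
\end{equation}

\begin{defn}[{\cite[Section 3]{Sh}}]
A finite nonempty set $\MC$ is a \emph{mobile cluster} if, for some $l$ and every $e\in\{\pm e_1,\dots,\pm e_d\}$, there are two moves that are legal whenever $\MC$ is empty:
\begin{enumerate}
\item a \emph{translation move}, with edges in $[-l,l]^d$, sending each $y\in\MC$ to $y+e$;
\item an \emph{exchange move}, realizing the transposition of $le$ and $(l+1)e$.
\end{enumerate}
The model is \emph{noncooperative} if it has a mobile cluster.
\end{defn}

The set $\{1,2\}$ is mobile in Example \ref{ex:BT}. The rectangle $\{1,2\}\times\{1,\dots,m\}$ is mobile in Example \ref{ex:slow}, with $l=m+2$: by rule (b) its sites can be shifted one at a time, starting from the front, and the exchange move takes one step.

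From now on we fix a mobile cluster $\MC$ of size $n$. Let $A_x$ be the indicator that $x+\MC$ is empty. The \emph{route} from $x$ to $y$ is the lattice path that adjusts the coordinates one after the other.

\begin{lem}\label{lem:move}
Let $y$ and $z$ be at distance more than $l$ from $x$. There is a move, legal whenever $A_x=1$, that realizes the transposition of $y$ and $z$. It uses each edge at most $C$ times, and stays within distance $C$ of the routes from $x$ to $y$ and from $y$ to $z$.
\end{lem}

\begin{proof}
Suppose that the cluster is at $v$, and let $\{w,w+e\}$ be an edge outside $v+[-l,l]^d$. If $d=1$, take $e$ pointing away from $v$. The positions $v'$ for which $v'+[-l,l]^d$ meets this edge form a box, and $v$ is connected to $w-(l+1)e$ outside this box. Translate the cluster along such a path, and then to $w-le$. This does not touch the edge. Apply the exchange move and reverse the translations. The result transposes $w$ and $w+e$. Hence, with $U=[-l-3,l+3]^d\setminus[-l,l]^d$, any permutation of a connected component of $v+U$ is realized by a move of bounded length.

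Let $d\ge2$, so that $U$ is connected. Mark the contents of $y$ and $z$, and translate the cluster along the two routes. Before each step, if exactly one mark lies in $v+U$, move it to distance $l+2$ from $v$. The translation then leaves both marks in place, and this mark is still in $v+U$ after the step. Eventually both marks lie in $v+U$. Transpose them, and reverse everything done before.

If $d=1$ and $y,z$ are on the same side of $x$, do the same in one component of $U$. If, say, $y<x<z$, first translate the cluster to the left. Seen from the cluster, each step applies the same bijection of $\Z$, equal to $w\mapsto w+1$ outside $[-l,l]$. An orbit coming from $-\infty$ is not periodic, so it leaves $[-l,l]$ to the right within $2l+1$ steps of entering. At that moment both marks are on the right, and we continue as before.
\end{proof}

The same procedure works on a large torus. For $d=1$ we then simply move to the right.

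Let $\Lambda$ be a cube of side $L$, or the torus $\T_L$, and let $V=L^d$. Let $\Lambda^+$ be the $C$-neighborhood of $\Lambda$, with $C$ large enough to contain the moves above. For a permutation invariant probability $\pi$ and $\delta\in(0,\frac12)$, set
\begin{gather*}
\cD_{\Lambda^+}(g)=\sum_{b\subset\Lambda^+}\pi[c_b(\nabla_bg)^2],\qquad
a_\Lambda=\frac1V\sum_{x\in\Lambda:\ x+\MC\subset\Lambda}A_x,\\
\Psi=\Psi_{\Lambda,\delta}=\min\big(1,(a_\Lambda/\delta-1)_+\big).
\end{gather*}
Note that $a_\Lambda\le q_\Lambda$.

\begin{lem}\label{lem:compare}
If $V\ge C/\delta$, then, with all sums over sites of $\Lambda$,
\begin{align}
\sum_x\ \sum_{y,z:\ |y-x|,|z-x|>l}\pi\big[A_x(\nabla_{y,z}g)^2\big]&\le CV^2L^2\,\cD_{\Lambda^+}(g),\label{eq:c1}\\
\frac1V\sum_{y,z}\pi\big[\One_{a_\Lambda\ge\delta/2}(\nabla_{y,z}g)^2\big]&\le C\delta^{-1}L^2\,\cD_{\Lambda^+}(g),\label{eq:c2}\\
\frac1V\sum_{y,z}\pi\big[(\nabla_{y,z}(\Psi g))^2\big]&\le C\delta^{-1}L^2\,\cD_{\Lambda^+}(g)+\frac{C}{\delta^2V}\,\pi\big[g^2\One_{a_\Lambda>0}\big].\label{eq:c3}
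\end{align}
\end{lem}

\begin{proof}
The moves of Lemma \ref{lem:move} have length at most $CL$, and a given edge is used by at most $CLV^2$ triples $(x,y,z)$. So \eqref{eq:path} gives \eqref{eq:c1}. If $a_\Lambda\ge\delta/2$, each pair $y,z$ admits at least $\delta V/4$ sites $x$ with $A_x=1$ in \eqref{eq:c1}, which gives \eqref{eq:c2}. For \eqref{eq:c3}, write
$\nabla_{y,z}(\Psi g)=\Psi(\eta^{y,z})\nabla_{y,z}g+g\nabla_{y,z}\Psi$.
Both terms vanish unless $a_\Lambda\ge\delta/2$, and $|\nabla_{y,z}\Psi|\le C/(\delta V)$.
\end{proof}

We combine this lemma with the Poincar\'e \cite{DS} and logarithmic Sobolev \cite{LY} inequalities of the Bernoulli--Laplace model. If $\pi$ is uniform on the configurations of $V$ sites with $qV$ vacancies, $0<q<1$, then
\begin{equation}\label{eq:BL}
\var_\pi g\le\frac CV\sum_{y,z}\pi[(\nabla_{y,z}g)^2],\qquad
\pi\Big[g^2\log\frac{g^2}{\pi[g^2]}\Big]\le\frac{C}{V}\log\frac1{\chi(q)}\sum_{y,z}\pi[(\nabla_{y,z}g)^2].
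\end{equation}

\section{Relaxation time in a closed system}\label{sec:gap}

Fix mobile clusters $\MC_1=\MC,\MC_2,\dots,\MC_s$. Let $\Omega_k^*$ be the set of configurations on $\T_L$ with $k$ vacancies in which a translate of some $\MC_j$ is empty. Let $\Omega_k$ be the set of \emph{ergodic} configurations, those connected to $\Omega^*_k$ by a legal move. The \emph{relaxation time} is the inverse spectral gap of $\mathcal L$ with respect to the uniform measure on $\Omega_k$. The hypothesis used in \cite[Theorem 5.6]{Sh} is $\Omega_k=\Omega_k^*$.

\begin{thm}\label{thm:gap}
Consider a noncooperative model in any dimension. Let $k=qL^d$ with $0<q<1$ and $L^d\ge Cq^{-2n}$. Then for every $f:\Omega_k\to\R$,
\[
\min_{M\in\R}\sum_{\eta\in\Omega_k^*}(f(\eta)-M)^2\le Cq^{-n}L^2\sum_{\eta\in\Omega_k}\sum_bc_b(\eta)(\nabla_bf(\eta))^2 .
\]
In particular, if $\Omega_k=\Omega_k^*$, the relaxation time is at most $Cq^{-n}L^2$.
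\end{thm}

\begin{thm}\label{thm:slow}
Consider Example \ref{ex:slow}, with the rectangle among the $\MC_j$. For $q>0$ small enough, $k=\lfloor qL^2\rfloor$ and $L$ large, the relaxation time is at least $cL^{m-1}$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:gap}}
Let $\Lambda=\T_L$, $\delta=q^n/48$, and let $\pi$ be uniform on all configurations with $k$ vacancies. Extend $f$ by $0$ outside $\Omega_k$, and write $\cD=\cD_{\Lambda}(f)$. Choose $M$ so that $F=f-M$ satisfies $\pi[\Psi F]=0$. We must bound $X=\pi[F^2\One_{\Omega_k^*}]$. By \eqref{eq:BL}, \eqref{eq:c3} and the assumption on $L$,
\begin{equation}\label{eq:many}
\pi[F^2\One_{a_\Lambda\ge2\delta}]\le\var_\pi(\Psi F)\le Cq^{-n}L^2\cD+X/4 .
\end{equation}

On the remaining set $S=\Omega_k^*\cap\{a_\Lambda<2\delta\}$ we use an existing cluster to build a new one. Sample $\eta$ from $\pi$, and independent uniform sites $w,z_1,\dots,z_n$. Let $y_1,\dots,y_n$ be the sites of $w+\MC$. Obtain $\eta'$ from $\eta$ by transposing $y_i$ and $z_i$ for $i=1,\dots,n$ in turn. All the configurations along the way have law $\pi$ and are independent of $(w,z_1,\dots,z_n)$.

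Let $G$ be the following event: $\eta\in S$, the $2n$ sites $y_i,z_i$ are distinct, all the $z_i$ are empty, and some $x+\MC_j$ is empty with $x$ farther from these $2n$ sites than the parameter $l$ of $\MC_j$. Given $\eta\in S$, the probability of $G$ is at least $q^n-C/V\ge q^n/2$. On $G$ we have $A_w(\eta')=1$ and $a_\Lambda(\eta')\le3\delta$. Averaging over $w$ gives
\[
\E[F(\eta')^2\One_G]\le\pi\big[F^2a_\Lambda\One_{a_\Lambda\le3\delta}\big]\le3\delta X .
\]
On $G$ the set $x+\MC_j$ stays empty throughout, and each pair $(y_i,z_i)$ is uniformly distributed before restricting to $G$. So \eqref{eq:c1}, applied to each $\MC_j$, gives $\E[(f(\eta')-f(\eta))^2\One_G]\le CL^2\cD$. Therefore
\[
\tfrac12q^n\,\pi[F^2\One_S]\le\E[F(\eta)^2\One_G]\le6\delta X+CL^2\cD .
\]
Together with \eqref{eq:many}, this yields $X\le X/2+Cq^{-n}L^2\cD$. \qed

\subsection{Proof of Theorem \ref{thm:slow}}
Fix $k-2m$ sites at distance more than $3R$ from each other and from the rows $1,\dots,m$. This is possible for small $q$. Let $S$ be the set of configurations whose vacancies are these sites, together with one pair at distance $1$ or $2$ in each of the $m$ rows. Then $|S|=(2L)^m$.

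Rule (a) preserves $S$, and lets each pair travel along its row. Aligning the pairs produces the rectangle, so $S\subset\Omega_k$. Rule (b) can change a configuration of $S$ only if all the pairs are within distance $R+1$ of one edge. This happens for at most $CL$ configurations, so the Dirichlet form of $\One_S$ is at most $CL/|\Omega_k|$. A vertical translate of $S$ is disjoint from $S$, so the variance of $\One_S$ is at least $|S|/(2|\Omega_k|)$. \qed

\section{Diffusion coefficient}\label{sec:forms}

Fix $q\in(0,1)$. A \emph{form} is an element $\xi=(\xi_\alpha)_{\alpha\le d}$ of the Hilbert space $\bigoplus_\alpha L^2(c_\alpha\mu_q)$, whose norm and inner product we denote by $\|\cdot\|_q$ and $\langle\cdot,\cdot\rangle_q$. We set $\xi_\alpha=0$ where $c_\alpha=0$, and
\[
\xi_{x+\bar e_\alpha}=\tau_x\xi_\alpha,\qquad \xi_\gamma=\sum_i\xi_{b_i}\circ\sigma_{i-1}\quad\text{for a move }\gamma=(b_1,\dots,b_k).
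\]
The form is \emph{closed} if, for every $\gamma$, $\xi_\gamma=0$ almost surely on the event that $\gamma$ is legal and $\sigma_\gamma\eta=\eta$. For $v\in\R^d$ and a local function $g$, the following forms are closed:
\[
(vw)_\alpha=v_\alpha w_\alpha,\quad\text{where }w_\alpha=\eta(0)-\eta(e_\alpha);\qquad (dg)_\alpha=\sum_x\nabla_{\bar e_\alpha}\tau_xg .
\]
Let $\mathcal E_q$ be the closure of the space of forms $dg$. The diffusion coefficient of \cite[Section 6]{Sh} is the symmetric matrix given by
\begin{equation}\label{eq:D}
2\chi(q)\;v\cdot D(q)v=\inf_{\zeta\in\mathcal E_q}\|vw+\zeta\|_q^2 .
\end{equation}
It is bounded, nonnegative and Borel in $q$. We set $D(0)=D(1)=0$. Let $\gamma_\alpha$ denote the translation move in the direction $e_\alpha$.

\begin{thm}\label{thm:forms}
In a noncooperative model, every closed form can be written as $\xi=vw+\zeta$ with $v\in\R^d$ and $\zeta\in\mathcal E_q$. Moreover,
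\begin{equation}\label{eq:slope}
\mu_q[A_0\,\xi_{\gamma_\alpha}]=nq^n(1-q)\,v_\alpha .
\end{equation}
\end{thm}

\subsection{Proof}
We follow Varadhan's scheme \cite{V}, \cite[Appendix 3]{KL}, with a truncation in place of the missing spectral gap. Here $\mu=\mu_q$, $\|\cdot\|$ is the norm of $L^2(\mu)$, and constants may depend on $q$ and $\xi$.

\subsubsection{A truncated potential}
Let $\Lambda$ be a cube of side $L$. Let $W$ be a cube containing $\Lambda^+$ and all the sites on which the rates of its edges depend. For $b\subset\Lambda^+$ put $\xi_b^W=\mu[\xi_b|\cF_W]$. These functions sum to zero along legal cycles in $\{0,1\}^W$ that use edges of $\Lambda^+$. Hence there is a function $G$ on $\{0,1\}^W$ with $\nabla_bG=\xi_b^W$ wherever $c_b>0$. In particular $\cD_{\Lambda^+}(G)\le CL^d$.

Subtract from $G$ a conditional median given $\cG_\Lambda$, truncate the result at $\pm L^{d+2}$, and call it $\hat G$. Then $|\nabla_{y,z}\hat G|\le|\nabla_{y,z}G|$ for $y,z\in\Lambda$. We claim that
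\begin{gather}
\sum_{y,z\in\Lambda}\|\nabla_{y,z}\hat G\|^2\le CL^{2d+2},\qquad\|\hat G\|^2\le CL^{d+2},\label{eq:G1}\\
\sup_{b\subset\Lambda}\|\nabla_b\hat G\|\le C\sqrt L,\qquad \sup_{b\subset\Lambda}\big\|\One_{c_b>0}\nabla_b\hat G-\xi_b^W\big\|\xrightarrow[L\to\infty]{}0.\label{eq:G2}
\end{gather}

The first bound follows from \eqref{eq:c2} with $\delta=q^n/2$, since $\mu(a_\Lambda<\delta/2)\le e^{-cL^d}$ and $|\hat G|\le L^{d+2}$. The second follows from the first by \eqref{eq:BL}, since $\hat G$ has conditional median $0$.

For the third, let $\kappa=1/(d+2)$. Outside an event of probability $Ce^{-cL^\kappa}$, there is $x\in\Lambda$ with $A_x=1$ whose distance to $b$ lies in $(l,L^\kappa]$. Summing over these $x$, Lemma \ref{lem:move} and \eqref{eq:path} give $\|\nabla_b\hat G\|^2\le CL^{\kappa d}L^{2\kappa}+o(1)$.

For the fourth, the bound on $\|\hat G\|$ shows that the truncation acts with probability $o(1)$. The functions $(\xi_b^W)^2$ are uniformly integrable, so the claim follows.

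\subsubsection{Averaging}
By \eqref{eq:G1} there is a cube $\Lambda'$, concentric with $\Lambda$ and of side between $L/4$ and $L/2$, whose inner boundary $\partial\Lambda'$ satisfies
\[
\sum_{x\in\partial\Lambda'}\sum_{y\in\Lambda}\|\nabla_{x,y}\hat G\|^2\le CL^{2d+1}.
\]
Let $G'=\mu[\hat G|\cF_{\Lambda'}]$ and $g=G'/|\Lambda'|$. Then
\[
(dg)_\alpha=\frac1{|\Lambda'|}\sum_x\tau_{-x}\nabla_{x+\bar e_\alpha}G' .
\]
First consider the edges contained in $\Lambda'$. Those whose rate is not $\cF_{\Lambda'}$-measurable contribute $O(L^{-1/2})$, by \eqref{eq:G2}. The contribution of the others converges to $\xi_\alpha$ in $L^2(c_\alpha\mu)$, by \eqref{eq:G2} and martingale convergence. There remain the edges leaving $\Lambda'$ through two opposite faces. Call their contributions $R_L^+$ (when $x\in\Lambda'$) and $R_L^-$ (when $x+e_\alpha\in\Lambda'$).

If $x$ is the endpoint in $\Lambda'$ of such an edge $b$, then $|\nabla_bG'|\le|\partial_xG'|$, where $\partial_xG'$ is the increment of $G'$ when $\eta(x)$ changes from $0$ to $1$. With $S=\Lambda\setminus\Lambda'$,
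\[
\chi(q)\,\partial_xG'=\mu\big[(\eta(x)-q)\hat G\,\big|\,\cF_{\Lambda'\setminus x}\big]
=\mu\Big[(q_S-q)\hat G-\frac1{2|S|}\sum_{y\in S}(\eta(x)-\eta(y))\nabla_{x,y}\hat G\,\Big|\,\cF_{\Lambda'\setminus x}\Big].
\]
By Cauchy--Schwarz, $\|\partial_xG'\|^2\le CL^{-d}\big(\|\hat G\|^2+\sum_{y}\|\nabla_{x,y}\hat G\|^2\big)$. Hence
\begin{equation}\label{eq:bdry}
\sum_{x\in\partial\Lambda'}\|\partial_xG'\|^2\le CL^{d+1},
\end{equation}
and $\|R^\pm_L\|\le C$. Let $R^\pm$ be weak limits along a subsequence.

Let $P=\{x:x_\alpha\le0\}\setminus\{0\}$, an infinite connected set. The function $R^+$ depends only on $P\cup\bar e_\alpha$, and changes sign under the exchange of $\bar e_\alpha$. Fix an edge $b\subset P$. Then $\nabla_b$ commutes with $\nabla_{\bar e_\alpha}$. In $\nabla_bR_L^+$, the terms with $x+b\subset\Lambda'$ contribute $O(L^{-1/2})$ by \eqref{eq:G2}. There are at most $C_bL^{d-2}$ other terms, and they contribute $O(L^{-1/2})$ by \eqref{eq:bdry}. So $\nabla_bR^+=0$. By the Hewitt--Savage law, $R^+$ depends only on $\eta(0)$ and $\eta(e_\alpha)$, and is therefore a multiple of $w_\alpha$. The same holds for $R^-$.

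Thus $dg$ converges weakly to $\xi-vw$ for some $v$. Since $\mathcal E_q$ is weakly closed, this proves the decomposition.

\subsubsection{The slope}
The left side of \eqref{eq:slope} is continuous in $\xi$. For $\xi=dg$ it equals
\[
\sum_x\big(\operatorname{Cov}(A_{e_\alpha},\tau_xg)-\operatorname{Cov}(A_0,\tau_xg)\big)=0 .
\]
For $\xi=vw$ we have $\xi_{\gamma_\alpha}=\sum_yv\cdot(\sigma y-y)\eta(y)$, where $\sigma=\sigma_{\gamma_\alpha}$. The displacements $\sigma y-y$ sum to $ne_\alpha$ over $\MC$, and so to $-ne_\alpha$ over its complement. This gives $q^n(n-nq)v_\alpha$. \qed

\section{The hydrodynamic equation}\label{sec:pde}

\begin{defn}\label{def:sol}
A function $u:[0,\infty)\times\T\to[0,1]$ is a \emph{solution} of \eqref{eq:pde} if, for every $T$:
\begin{enumerate}
\item $t\mapsto u_t$ is weakly continuous;
\item $\max(u,\delta)\in L^2(0,T;H^1(\T))$ for every $\delta>0$;
\item $\nabla u\cdot D(u)\nabla u$ is integrable on $[0,T]\times\T$, where $\nabla u$ is defined by (2) on $\{u>0\}$ and is $0$ elsewhere;
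\item equation \eqref{eq:pde} holds in the sense of distributions.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:unique}
Solutions are continuous in time with values in $L^1(\T)$. Any two solutions satisfy $\|u_t-v_t\|_1\le\|u_0-v_0\|_1$.
\end{thm}

\subsection{Proof}
We adapt the arguments of Alt and Luckhaus \cite{AL} and of Chen and Perthame \cite{CP}. They require no regularity of $D$. Let $j=-D(u)\nabla u$, which is square integrable.

First, for $S\in C^2[0,1]$ and smooth $J$, the function $E(t)=\int JS(u_t)$ is absolutely continuous, with
\begin{equation}\label{eq:chain}
E'(t)=\int\big(S'(u)\nabla J+JS''(u)\nabla u\big)\cdot j .
\end{equation}
By linearity and dominated convergence, we may assume that $J\ge0$ and that $S$ is convex, and affine near $0$. Then $JS'(u)\in L^2(0,T;H^1)$. For almost all $t$ and all $t'$,
\[
E(t')-E(t)\ge\int JS'(u_t)(u_{t'}-u_t)=\int_t^{t'}\!\!\int\nabla(JS'(u_t))\cdot j_s\,ds .
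\]
Taking $t'=t\pm\eps$ and $\eps\to0$ gives \eqref{eq:chain} in the sense of distributions. Let $\tilde E$ be the continuous version of $E$. Fix $t'$ and average over $t\in[t',t'+\eps]$. The right side tends to $0$ by Cauchy--Schwarz, so $E(t')\ge\tilde E(t')$. Weak lower semicontinuity gives the opposite inequality, which proves \eqref{eq:chain}. The case $S(u)=u^2$ gives strong continuity.

Now let $u=u(t,x)$ and $v=v(t,y)$ be solutions, let $\rho=\rho(x-y)$ be a smooth mollifier, and let $\Sigma=D^{1/2}$. Let $S$ be even, with $S(0)=0$ and $S''/2$ a mollifier on $\R$. The product rule and \eqref{eq:chain} give the derivative of $\iint\rho\,S_1(u)S_2(v)$ when $\rho$ is a trigonometric polynomial. By approximation we obtain
\begin{gather*}
\frac d{dt}\iint\rho\,S(u-v)=\iint\nabla^2\rho:B-\iint\rho\,S''(u-v)\big(|\Sigma(u)\nabla u|^2+|\Sigma(v)\nabla v|^2\big),\\
B=\int_0^uS'(z-v)D(z)\,dz-\int_0^vS'(u-z)D(z)\,dz .
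\end{gather*}
Here we integrated by parts, using $\dv\int_0^u\psi(z)\Sigma(z)dz=\psi(u)\Sigma(u)\nabla u$ for bounded Borel $\psi$. This identity holds for $\max(u,\delta)$, and passes to the limit by (3).

Bound the sum of squares from below by $2\Sigma(u)\nabla u\cdot\Sigma(v)\nabla v$, and integrate by parts in $x$ and in $y$. The derivative is then at most
\[
\iint\nabla^2\rho:(B+2K),\qquad K=\int_0^u\!\!\int_0^vS''(z-z')\Sigma(z)\Sigma(z')\,dz'dz .
\]
Let $S\to|\cdot|$, and put $\Phi(u)=\int_0^uD$. Then, boundedly,
\[
B\to\Phi(u)+\Phi(v)-4\Phi(u\wedge v),\qquad K\to2\Phi(u\wedge v).
\]
So $B+2K$ tends to a function of $x$ plus a function of $y$, whose integral against $\nabla^2\rho$ vanishes. Hence $\iint\rho\,|u-v|$ is nonincreasing. Finally let $\rho$ tend to a point mass. \qed

\section{Hydrodynamic limit}\label{sec:hydro}

\begin{defn}
Probability measures $m_N$ on $\{0,1\}^{\T_N}$ are in \emph{local equilibrium} with a measurable profile $u:\T\to[0,1]$ if, for all local $g$ and continuous $J$,
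\[
\langle g,J\rangle_N:=N^{-d}\sum_{y\in\T_N}J(y/N)\,\tau_yg\ \longrightarrow\ \int_\T J(x)\,\mu_{u(x)}[g]\,dx\quad\text{in probability.}
\]
\end{defn}

Every profile is attained, for instance by the product measures whose parameter at $y$ is the mean of $u$ over the corresponding cell. It is also attained by almost every sequence of configurations sampled from these measures.

\begin{thm}\label{thm:hydro}
Consider a noncooperative kinetically constrained lattice gas in any dimension, and a measurable $u_0:\T\to[0,1]$. Then \eqref{eq:pde} has a unique solution $u$ starting from $u_0$. Let $(\eta_t)$ be the process on $\T_N$ generated by $N^2\mathcal L$. If the laws of $\eta_0$ are in local equilibrium with profile $u_0$, then for every $t>0$ the laws of $\eta_t$ are in local equilibrium with profile $u_t$.
\end{thm}

\subsection{Proof}
For $x\in\T$ and $r<\frac18$, let $B_r(x)=x+[-r,r]^d$, and let $\Lambda_r(x)$ be the lattice cube of radius $\lfloor rN\rfloor$ centered at $\lfloor Nx\rfloor$.

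\subsubsection{Static entropy estimates}
Let $m$ be a probability on $\{0,1\}^{\T_N}$, with density $f$ with respect to $\mu_p$, $0<p<1$. Let $H_W(m|p)$ be the relative entropy of its marginal on $W$ with respect to $\mu_p$. It is increasing in $W$. Put $H(m)=H_{\T_N}(m|\frac12)$, and
\[
I_b(m)=\mu_p\big[c_b(\nabla_b\sqrt f)^2\big],\qquad \Ent_\Lambda(f)=\mu_p\Big[f\log\frac f{\mu_p[f|\cG_\Lambda]}\Big].
\]
For a given $m$, these two quantities do not depend on $p$.

Suppose that $G$ depends on $V$ sites and changes by at most $C_G/V$ when one of them is flipped. Let $\pi$ be a product measure, and let $H$ be the relative entropy of $m$ with respect to $\pi$ on these sites. McDiarmid's exponential bound and the entropy inequality give
\begin{equation}\label{eq:conc}
m\big[\,|G-\pi[G]|\,\big]\le C\,C_G\sqrt{(H+1)/V}.
\end{equation}

The next lemma splits entropy between two scales, in the spirit of \cite{GOVW}.

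\begin{lem}\label{lem:static}
Let $\Lambda$ be a cube of side $L$, with $V=L^d\ge C/\delta$, and let $\Psi=\Psi_{\Lambda,\delta}$. Then
\begin{align}
\Ent_\Lambda(\Psi^2f)&\le C_\delta\Big(1+L^2\sum_{b\subset\Lambda^+}I_b(m)\Big)+\omega(\delta)V,\label{eq:s1}\\
\Ent_\Lambda(f)&\le\Ent_\Lambda(\Psi^2f)+V\,m\big[\omega(q_\Lambda)(1-\Psi^2)\big].\label{eq:s2}
\end{align}
If $\Lambda_i\subset W$ are disjoint cubes of side $L$, then
\begin{equation}\label{eq:s3}
H_W(m|p)\le\sum_i\Big(\Ent_{\Lambda_i}(f)+V\,m[h(q_{\Lambda_i}|p)]+\log(V+1)\Big)+C_p\Big|W\setminus\bigcup_i\Lambda_i\Big|.
\end{equation}
\end{lem}

\begin{proof}
An atom of $\cG_\Lambda$ has at most $e^{V\omega(q_\Lambda)}$ elements. So on this atom the entropy of a nonnegative function is at most $V\omega(q_\Lambda)$ times its mean. This proves \eqref{eq:s2}, because $\Ent_\Lambda$ is subadditive. It also bounds the contribution to \eqref{eq:s1} of the atoms with $q_\Lambda>1-\delta$. If $q_\Lambda<\delta$, then $\Psi=0$. On the other atoms, apply \eqref{eq:BL} and \eqref{eq:c3} with $g=\sqrt f$.

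In \eqref{eq:s3}, each site outside the cubes adds at most $C_p$. On the union of the cubes, split the relative entropy into that of the vector $(q_{\Lambda_i})_i$ and the conditional one. The first is bounded using $\mu_p(q_\Lambda=q)\ge e^{-Vh(q|p)}/(V+1)$ for $qV\in\{0,\dots,V\}$. The second can only increase if we also condition on the sites outside the cubes. The reference measure is then a product over $i$, and tensorization of entropy gives the bound $\sum_i\Ent_{\Lambda_i}(f)$.
\end{proof}

\begin{lem}\label{lem:loceq}
Suppose that under $m_N$ the function $x\mapsto\eta(\lfloor Nx\rfloor)$ converges weakly to $u$ in probability, and that $\limsup N^{-d}H(m_N)\le\int h(u)+\eps$. Then
\[
\limsup_Nm_N\Big[\,\Big|\langle g,J\rangle_N-\int J\mu_u[g]\Big|\,\Big]\le C_{g,J}\sqrt\eps .
\]
\end{lem}

\begin{proof}
Let $v:\T\to(0,1)$ be continuous, and let $\pi_N$ be the product measure with parameters $v(y/N)$. The function $\log(d\pi_N/d\nu)$ is affine in $\eta$. So the relative entropy of $m_N$ with respect to $\pi_N$ is at most $N^d(\eps+\int h(u|v)+o(1))$. Apply \eqref{eq:conc}, and choose $v$ so that $\int h(u|v)\to0$.
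\end{proof}

\subsubsection{Conditioned dynamics}
We will condition the process in order to make its limit deterministic. Call a sequence of path laws $Q=Q_N$ \emph{admissible} if $Q\le e^{\kappa_N}P'$, where $\kappa_N=o(N^d)$ and $P'$ is the law of the process from some initial distribution. Let $Q_t$ be the law of $\eta_t$, let $f_t$ be its density, and put
\[
I(t)=N^{2-d}\sum_bI_b(Q_t).
\]
For bounded $g_b(s,\eta)$ that vanish when $\eta^b=\eta$, let $\sum g$ be the sum of $g_b(s,\eta_{s-})$ over the jumps in $(t,t']$, where $b$ is the edge exchanged at time $s$. The exponential martingale of $P'$ and Jensen's inequality give
\begin{equation}\label{eq:basic}
Q\Big[\sum g\Big]\le\kappa_N+N^2\int_t^{t'}\sum_bQ_s\big[c_b(e^{g_b}-1)\big]\,ds .
\end{equation}

Part (2) of the next lemma is a version of the local entropy estimates of Holley and Stroock \cite{HS} and Fritz \cite{Fr}.

\begin{lem}\label{lem:dyn}
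Let $Q$ be admissible and $t\le t'$.
\begin{enumerate}
\item $H(Q_{t'})+N^d\int_t^{t'}I\le H(Q_t)+2\kappa_N$. In particular $\int_0^\infty I\le C$.
\item For $rN\ge C$,
\[
H_{\Lambda_r(x)}(Q_{t'}|p)\le H_{\Lambda_{2r}(x)}(Q_t|p)+C_p\,\frac{t'-t}{r^2}\,(rN)^d+4\kappa_N,
\]
where $C_p$ is bounded on compact subsets of $(0,1)$.
\item If $g_b=O(1/N)$ and $g_b(s,\eta^b)=-g_b(s,\eta)$, then, with densities taken with respect to $\nu$,
\[
N^{-d}Q\Big[\sum g\Big]=-\frac{N^{2-d}}2\int_t^{t'}\sum_b\nu[c_b\,g_b\nabla_bf_s]\,ds+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (3), apply \eqref{eq:basic} to $\pm\lambda g$, expand the exponential, divide by $\lambda N^d$, and let $N\to\infty$ and then $\lambda\to0$. Antisymmetry gives $\nu[fc_bg_b]=-\frac12\nu[c_bg_b\nabla_bf]$.

For (1) and (2) we may assume that $f_s$ is bounded away from zero. Indeed, \eqref{eq:basic} also holds for a mixture of $Q$ with a stationary process, whose weight we can send to $0$ at fixed $N$. The function $s\mapsto f_s$ is Lipschitz. If $f_s^W$ is the density of the marginal on $W$, then $Q_s[\partial_s\log f^W_s]=0$. So for $g_b=\nabla_b\log f_s^W$, the left side of \eqref{eq:basic} is the increment of $H_W$. Now (1) follows by taking $g_b=\frac12\nabla_b\log f_s$, since then $Q_s[c_b(e^{g_b}-1)]=-\frac12I_b(Q_s)$.

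For (2), take cubes $\Lambda_r(x)=W_0\subset W_1\subset\dots\subset W_M\subset\Lambda_{2r}(x)$, with $M\ge rN/C$, such that if $b$ meets $W_k$ then $b\subset W_{k+1}$ and $c_b$ is $\cF_{W_{k+1}}$-measurable. Let $f_k$ be the marginal density on $W_k$ with respect to $\mu_p$. Use the weights $\lambda_k=2(M-k)/(M(M+1))$ for $0\le k<M$, which sum to $1$, and take
\[
g_b=\frac14\sum_j\lambda_jX_j,\qquad X_j=\nabla_b\log f_j .
\]
It suffices to show that $Q_s[c_b(e^{g_b}-1)]\le C_p/M^2$ for each edge $b$ meeting $W_{M-1}$.

Let $k$ be the first index for which $b$ meets $W_k$, so that $X_j=0$ for $j<k$. Put $\theta=\lambda_k/2$. By convexity,
\[
e^{g_b}-1\le\frac12(e^{\theta X_k}-1)+\sum_{j>k}\frac{\lambda_j}2(e^{X_j/2}-1).
\]
Write $G=f_{k+1}$, $X=X_k$ and $K=\mu_p[c_b(\nabla_b\sqrt G)^2]\le C$. For $j>k$, convexity of the Dirichlet form gives
\[
Q_s[c_b(e^{X_j/2}-1)]=-\tfrac12\mu_p\big[c_b(\nabla_b\sqrt{f_j})^2\big]\le-K/2 .
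\]
For the first term, pair $\eta$ with $\eta^b$:
\begin{align*}
Q_s[c_b(e^{\theta X}-1)]&=\mu_p\Big[c_b\One_{X>0}\Big((-\nabla_bG)(1-e^{-\theta X})+2G(\cosh\theta X-1)\Big)\Big]\\
&\le\mu_p\Big[c_b\Big(2\theta\,|\nabla_b\sqrt G|\sqrt G\,X_++\theta^2Ge^X\Big)\Big]\le C_p(\theta\sqrt K+\theta^2).
\end{align*}
In the last step we used $X_+^2\le e^X$ and $\mu_p[Ge^X]\le C_p$. The latter holds because $e^X$ is at most the sum of the four $\cF_{W_k}$-measurable ratios $f_k(\eta')/f_k(\eta)$, where $\eta'$ is obtained by flipping a subset of $b$. Altogether,
\[
Q_s[c_b(e^{g_b}-1)]\le C_p(\lambda_k\sqrt K+\lambda_k^2)-\frac K4\sum_{j>k}\lambda_j .
\]
For $k<M-1$ we have $\lambda_k^2\le CM^{-2}\sum_{j>k}\lambda_j$, and we optimize over $K$. For $k=M-1$ we have $\lambda_k\le2M^{-2}$. In both cases the bound is $C_p/M^2$.
\end{proof}

We will also use the following consequence of Cauchy--Schwarz:
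\begin{equation}\label{eq:L1}
N^{1-d}\sum_b\nu\big[c_b|\nabla_bf_t|\big]\le C\sqrt{I(t)}.
\end{equation}

\subsubsection{Choice of a limit}
Let $P_N$ be the law of the process in the theorem. Fix $t_0>0$, and events $\mathcal B_N$ whose probabilities are bounded below along a subsequence. We will find a further subsequence, and events $E_N\subset\mathcal B_N$, with the following property: under $Q=P_N(\cdot|E_N)$, the laws of $\eta_{t_0}$ are in local equilibrium with profile $u_{t_0}$, where $u$ is a solution starting from $u_0$.

This implies the theorem. Taking for $\mathcal B_N$ the whole space gives existence, and Theorem \ref{thm:unique} gives uniqueness. If the convergence failed at time $t_0$, we could take for $\mathcal B_N$ the event of a fixed deviation, and reach a contradiction.

First note that for local $g$ and fixed $k$,
\begin{equation}\label{eq:micro}
\frac1k\int_0^k\langle g,1\rangle_N(\eta_{s/N^2})\,ds\longrightarrow\int\mu_{u_0(x)}[g]\,dx\quad\text{in $P_N$-probability.}
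\end{equation}
Indeed, in the graphical construction, $\tau_yg(\eta_{s/N^2})$ agrees, outside an event of probability $\eps$, with a function of $\eta_0$ and of the clocks within a bounded distance of $y$. The law of large numbers for the clocks replaces it by $\tau_yg'(\eta_0)$, where $g'$ is local. By stationarity, $|\mu_q[g']-\mu_q[g]|\le C_g\eps$ for all $q$.

The two fields $\eta_t(\lfloor Nx\rfloor)$ and $A_{\lfloor Nx\rfloor}(\eta_t)$ lie in the unit ball of $L^\infty([0,\infty)\times\T)$, which is compact and metrizable in the weak-$*$ topology. Along a subsequence, their joint law under $P_N(\cdot|\mathcal B_N)$ converges. Pick a point $(u,a)$ in the support of the limit. Let $E_N$ be the part of $\mathcal B_N$ on which the fields lie in a ball around $(u,a)$ whose radius tends to $0$ slowly enough. Then $Q$ is admissible, and under $Q$ the fields converge in probability to the deterministic pair $(u,a)$. If the radius shrinks slowly enough, any given countable family of convergences in $P_N$-probability remains valid under $Q$. We ensure this for \eqref{eq:micro} with integer $k$, and for the initial density.

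Let $J$ be smooth, and put $Y_t=N^{-d}\sum_yJ(y/N)\eta_t(y)$. For every admissible law, Lemma \ref{lem:dyn}(1),(3) and \eqref{eq:L1} bound the mean of $Y_{t'}-Y_t$ in absolute value by $C_J|t'-t|^{1/2}+o(1)$. Conditioning $Q$ on an event of probability bounded below preserves admissibility. Hence $Q(|Y_{t'}-Y_t|>2C_J|t'-t|^{1/2})\to0$ for $t'\neq t$. Averaging over $t'$ near $t$, we see that $u$ has a weakly continuous version starting from $u_0$, and that $Y_t\to\int Ju_t$ in probability for \emph{every} $t$. In particular $\int u_t=\int u_0$.

Passing to a subsequence, we also assume that $N^{-d}H(Q_{t_0})$ converges, and that there are probability measures $\Pi_{t,x}$ on $\{0,1\}^{\Z^d}$ such that $Q_t[\tau_{\lfloor Nx\rfloor}g]$ converges weakly-$*$ to $\Pi_{t,x}[g]$ for every local $g$.

\subsubsection{The fluid region}
Let $g^r(t,x)$ be the mean of $\tau_yg(\eta_t)$ over $y\in\Lambda_r(x)$, and write $a^r$ when $g=A_0$. We call $\{a>0\}$ the \emph{fluid region}.

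\begin{lem}\label{lem:fluid}
Almost everywhere $a\in\{0,u^n\}$, and $\Pi_{t,x}=\mu_{u(t,x)}$ in the fluid region. Moreover, for every $T$,
\begin{equation}\label{eq:strong}
\lim_{r\to0}\limsup_N\int_0^T\!\!\int Q\big[\,|a^r-a|\,\big]\,dx\,dt=0 .
\end{equation}
\end{lem}

\begin{proof}
We first show that for every local $g$,
\begin{equation}\label{eq:repl}
\lim_{r\to0}\limsup_N\sup_{0\le s\le r^3}\int_0^T\!\!\int Q\Big[a^r(t,x)\,\big|g^r(t+s,x)-\mu_{u(t,x)}[g]\big|\Big]dx\,dt=0 .
\end{equation}
Fix $\delta,r,t,x$. Let $\Lambda=\Lambda_{2r}(x)$, $V=|\Lambda|$ and $\Psi=\Psi_{\Lambda,\delta}(\eta_t)$. For large $N$ we have $a^r(t,x)\le C(\delta+\Psi^2)$. Let $\bar u$ be the mean of $u_t$ over $B_{2r}(x)$, and let $p$ be the point of $[\delta,1-\delta]$ closest to $\bar u$. Then $h(\bar u|p)\le2\delta$, and $q_\Lambda(\eta_t)\to\bar u$ in probability.

If $Z=Q[\Psi^2]\le\delta$, the integrand in \eqref{eq:repl} is at most $C_g\delta$. Otherwise $Q'=\Psi^2Q/Z$ is admissible, with $\kappa_N$ increased by $\log(1/\delta)$. Apply \eqref{eq:s3} to $Q'_t$ with the single cube $\Lambda$, then \eqref{eq:s1}, and then Lemma \ref{lem:dyn}(2). This gives
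\[
\frac ZV\,H_{\Lambda_r(x)}(Q'_{t+s}|p)\le\Theta:=C_\delta r^2I(t,x)+\omega(\delta)+2\delta+C_\delta r+o(1),
\]
where $I(t,x)=N^2V^{-1}\sum_{b\subset\Lambda^+}I_b(Q_t)$. The term $o(1)$ is bounded and does not depend on $s$. By \eqref{eq:conc},
\[
Q\big[\Psi^2\,|g^r(t+s,x)-\mu_p[g]|\big]\le C_g\sqrt\Theta+o(1).
\]
We also have $\int I(t,x)dx\le CI(t)$ and $|\mu_p[g]-\mu_u[g]|\le C_g(\delta+|\bar u-u|)$. Integrate, and let $N\to\infty$, $r\to0$ and $\delta\to0$ in this order. This proves \eqref{eq:repl}.

In the rest of the proof, convergence is in $L^1(Q\otimes dt\,dx)$, as $N\to\infty$ and then $r\to0$. Use \eqref{eq:repl} with $g=A_0$, at $s$ and at $0$. It gives $a^r(t,x)\,|a^r(t+s,x)-a^r(t,x)|\to0$. Hence $(a^r(t,x)-a^r(t+s,x))_+\to0$, uniformly in $s\le r^3$. The average of $a^r(t+s,x)$ over $s\in[0,r^3]$ is a space-time average of the second field, so it converges to $a$. Thus $(a^r-a)_+\to0$. The integral of $a^r-a$ also tends to $0$, so \eqref{eq:strong} follows.

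Now \eqref{eq:repl} with $s=0$ gives $a\,|g^r-\mu_u[g]|\to0$. This identifies $\Pi$ in the fluid region, and for $g=A_0$ it gives $a\,|a-u^n|=0$.
\end{proof}

\subsubsection{Fick's law in the fluid region}
Let $\phi=a^{1/n}$. It equals $u$ in the fluid region and $0$ elsewhere.

\begin{lem}\label{lem:fick}
We have $a\in L^2(0,T;H^1)$ for every $T$, and $\partial_tu+\dv j=0$ for some $j\in L^2([0,\infty)\times\T)$. In the fluid region, with $\nabla\phi=\nabla a/(n\phi^{n-1})$,
\begin{equation}\label{eq:fick}
j=-D(\phi)\nabla\phi,\qquad \mathcal I:=\iint_{\phi>0}\frac{\nabla\phi\cdot D(\phi)\nabla\phi}{\phi}<\infty .
\end{equation}
\end{lem}

\begin{proof}
Densities are taken with respect to $\nu$. Let $G(t,x,\eta)$ be a finite sum of products $J(t,x)g(\eta)$, with $g$ local and $J$ smooth and compactly supported in $t>0$. Define
\[
\ell^N_\alpha(G)=N^{1-d}\int\sum_y\nu\big[\tau_y\big(c_\alpha G(t,\tfrac yN,\cdot)\big)\,\nabla_{y+\bar e_\alpha}f_t\big]\,dt .
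\]
Let $\Pi^\alpha_{t,x}$ be the average of $\Pi_{t,x}$ and its image under the exchange of $\bar e_\alpha$. It equals $\mu_u$ in the fluid region. Writing $\nabla_bf=(\sqrt{f(\eta)}+\sqrt{f(\eta^b)})\nabla_b\sqrt f$ and using Cauchy--Schwarz,
\[
\limsup_N\ell_\alpha^N(G)^2\le C\iint\Pi^\alpha_{t,x}[c_\alpha G^2].
\]
By a diagonal argument and the Riesz theorem, there are $\xi_\alpha(t,x,\eta)$ with $\iint\Pi^\alpha[c_\alpha\xi_\alpha^2]<\infty$ such that, along a subsequence,
\[
\ell^N_\alpha(G)\longrightarrow\iint\Pi^\alpha_{t,x}[c_\alpha G\,\xi_\alpha]\quad\text{for all }G.
\]
For almost every $(t,x)$ with $0<\phi<1$, $\xi(t,x,\cdot)$ is a form for the density $q=\phi(t,x)$. We derive four properties of this form. Each uses only countably many test functions.

Let $\gamma$ be a move, and let $g$ be local and vanish where $\gamma$ is not legal. Write $\sigma^y$ for the permutation realized by the translate $y+\gamma$. Telescope along $\gamma$, and change variables in each term. By \eqref{eq:L1}, shifting the argument of $J$ by $O(1/N)$ has no effect in the limit. So
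\begin{equation}\label{eq:tel}
N^{1-d}\int\sum_yJ(t,\tfrac yN)\,\nu\big[\tau_yg\,(f_t\circ\sigma^y-f_t)\big]dt\longrightarrow\iint J\,\Xi,
\end{equation}
where $\Xi\in L^2(dt\,dx)$, and $\Xi=\mu_q[g\,\xi_\gamma]$ where $0<\phi<1$.

(i) If $g$ is supported on $\{\sigma_\gamma\eta=\eta\}$, the left side of \eqref{eq:tel} vanishes. So $\xi$ is closed.

(ii) If $\gamma=\gamma_\alpha$ and $g=A_0$, the expectation in \eqref{eq:tel} is $Q_t[A_{y+e_\alpha}-A_y]$, and the left side tends to $-\iint a\,\partial_\alpha J$. So $\partial_\alpha a=\Xi\in L^2$, and $\partial_\alpha a=\mu_q[A_0\xi_{\gamma_\alpha}]$ where $0<\phi<1$.

(iii) Apply Lemma \ref{lem:dyn}(3) to $g_b=\nabla_bF_t$, where $F_t=N^{-1}\sum_yJ(t,y/N)\tau_yg$. The sum over jumps equals $-\int\partial_tF_t(\eta_t)dt=O(N^{d-1})$. Also
\[
\nabla_{y+\bar e_\alpha}F_t=N^{-1}J(t,y/N)\,\tau_y(dg)_\alpha+O(N^{-2}).
\]
Hence $\sum_\alpha\ell_\alpha^N(J\,(dg)_\alpha)\to0$, so $\xi$ is orthogonal to $\mathcal E_q$.

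(iv) The same computation with $F_t=\sum_yJ(t,y/N)\eta(y)$ gives
\[
\partial_tu+\dv j=0,\qquad j_\alpha=-\tfrac12\Pi^\alpha[c_\alpha w_\alpha\xi_\alpha].
\]

By (i), (ii) and Theorem \ref{thm:forms}, $\xi\in vw+\mathcal E_q$, with $\nabla\phi=\chi(q)v$. By (iii), $\xi$ is the projection of $vw$ on the orthogonal complement of $\mathcal E_q$. So \eqref{eq:D} and polarization give
\[
\langle v'w,\xi\rangle_q=2\chi(q)\,v'\cdot D(q)v\quad(v'\in\R^d),\qquad\|\xi\|_q^2=\frac{2\,\nabla\phi\cdot D(\phi)\nabla\phi}{\chi(\phi)} .
\]
This proves \eqref{eq:fick} where $0<\phi<1$. On $\{\phi=1\}$, both $j$ and $\nabla a$ vanish almost everywhere.
\end{proof}

\subsubsection{No freezing}
It remains to show that $\phi=u$. By \eqref{eq:strong}, after passing to a subsequence, for almost every $t$ the field $A_{\lfloor Nx\rfloor}(\eta_t)$ converges weakly to $a_t$ in probability. Call $t$ \emph{regular} if this holds, if $a_t\in\{0,u_t^n\}$ almost everywhere, and if $\liminf_NI(t)<\infty$. By Fatou's lemma, almost every time is regular.

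\begin{lem}\label{lem:entropy}
For every $t>0$, $\limsup N^{-d}H(Q_t)\le\int h(u_0)$. If $t$ is regular, then
\begin{equation}\label{eq:entreg}
\liminf_NN^{-d}H_{W}(Q_t|p)\le\int_{B}\big(h(u_t|p)+\omega(u_t)\One_{a_t=0}\big),
\end{equation}
where $(W,B)$ is either $(\Lambda_{r}(x),B_{r}(x))$ or $(\T_N,\T)$.
\end{lem}

\begin{proof}
For \eqref{eq:entreg}, pass to a subsequence on which $I(t)$ is bounded. Apply Lemma \ref{lem:static} to a maximal grid of cubes of side $L=\lfloor\eps N\rfloor$ in $W$. The Dirichlet forms contribute at most $C_\delta\eps^2I(t)N^d$. In each cube, $q_\Lambda$ and $a_\Lambda$ converge to the means of $u_t$ and $a_t$. Let $N\to\infty$, $\eps\to0$ and $\delta\to0$, in this order.

For the first claim, fix $\delta$, $L$ and an integer $k$. Apply Lemma \ref{lem:static} to $Q_s$ with $W=\T_N$ and $p=\frac12$. Average over all translates of the grid, and over $s\in[0,k/N^2]$. By Lemma \ref{lem:dyn}(1), $H(Q_t)\le H(Q_s)+2\kappa_N$, and the average of $\sum_bI_b(Q_s)$ is at most $CN^d/k$. By \eqref{eq:micro}, the upper limit is at most
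\[
C_\delta\Big(\frac{L^2}k+\frac{\log(V+1)}V\Big)+\omega(\delta)+\int\mu_{u_0(x)}\big[h(q_\Lambda)+\omega(q_\Lambda)(1-\Psi^2)\big]dx .
\]
Let $k\to\infty$, $L\to\infty$ and $\delta\to0$, in this order.
\end{proof}

\begin{lem}\label{lem:nofreeze}
For every $\delta\in(0,\frac12)$ there is $\eps>0$ with the following property. Let $t<t'$ be regular, with $t'-t\le\eps r^2$. Suppose that for some $p\in[\delta,1]$ the mean of $|a_t-p^n|$ over $B_{2r}(x)$ is at most $\eps$. Then the mean of $a_{t'}$ over $B_r(x)$ is at least $\delta^n/2$.
\end{lem}

\begin{proof}
Let $\delta'<\delta$ and $p'=\min(p,1-\delta')$, so that $p'\ge\delta$ and $h(p|p')\le2\delta'$. Outside a fraction $\sqrt\eps$ of $B_{2r}(x)$ we have $|a_t-p^n|\le\sqrt\eps$. For small $\eps$, this forces $a_t>0$ and $u_t$ close to $p$. So, if $\eps$ is small depending on $\delta$ and $\delta'$, the mean of $h(u_t|p')+\omega(u_t)\One_{a_t=0}$ over $B_{2r}(x)$ is at most $3\delta'$. By \eqref{eq:entreg} and Lemma \ref{lem:dyn}(2),
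\[
\liminf_N\frac{H_{\Lambda_r(x)}(Q_{t'}|p')}{|\Lambda_r(x)|}\le C\delta'+C_{\delta'}\eps .
\]
For small $\eps$ this is at most $2C\delta'$. By \eqref{eq:conc}, the mean of $a_{t'}$ over $B_r(x)$ is then within $C\sqrt{\delta'}$ of $(p')^n\ge\delta^n$. Choose $\delta'$ small enough.
\end{proof}

Combined with the regularity of $a$, this lemma shows that freezing has rate zero.

\begin{lem}\label{lem:rate}
For all $\delta\in(0,\frac12)$ and $T$, as $s\to0$,
\[
\big|\{(t,x):t\le T,\ \phi(t,x)\ge\delta,\ \phi(t+s,x)=0\}\big|=o(s).
\]
\end{lem}

\begin{proof}
Take $\eps$ from Lemma \ref{lem:nofreeze}, and put $r=\sqrt{s/\eps}$. Let $O_r(t,x)$ be the mean of $|a_t-a(t,x)|$ over $B_{2r}(x)$. Apply Lemma \ref{lem:nofreeze} with $p=\phi(t,x)$. At almost every point of the set in question, either $O_r(t,x)>\eps$ or $O_r(t+s,x)\ge2^{-d-1}\delta^n$.

Since $a\in L^2(0,T+1;H^1)$, the functions $O_r/r$ converge in $L^2$ as $r\to0$. Their squares are therefore uniformly integrable. For every $\theta>0$, on $[0,T+1]\times\T$,
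\[
|\{O_r\ge\theta\}|\le\frac{r^2}{\theta^2}\iint\Big(\frac{O_r}r\Big)^2\One_{O_r/r\ge\theta/r}=o(r^2).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:allfluid}
Almost everywhere, $\phi=u$.
\end{lem}

\begin{proof}
We show that the fluid mass $\int\phi_t$ cannot decrease. For small $\eps>0$, define a convex function $\beta$ by
\[
\beta(0)=\beta'(0)=0,\qquad\beta''(z)=\frac{\One_{\eps^2\le z\le\eps}}{z\log(1/\eps)} .
\]
Then $0\le\beta'\le1$ and $|\beta(z)-z|\le\eps$. Moreover, $\beta'(\phi)$ is a Lipschitz function of $a$, so it lies in $L^2(0,T;H^1)$. By convexity, and since $\phi\in\{0,u\}$,
\[
\beta(\phi_{t+s})-\beta(\phi_t)\ge\beta'(\phi_t)(u_{t+s}-u_t)-\One_{\phi_t\ge\eps^2,\ \phi_{t+s}=0}.
\]
Integrate over $[t_1,t_2]\times\T$, divide by $s$, and let $s\to0$. The last term disappears by Lemma \ref{lem:rate}. In the other term we use $\partial_tu+\dv j=0$. Since $\beta''(\phi)$ vanishes outside the fluid region, \eqref{eq:fick} gives, for almost all $t_1<t_2$,
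\[
\int\beta(\phi_{t_2})-\int\beta(\phi_{t_1})\ge\int_{t_1}^{t_2}\!\!\int\beta''(\phi)\nabla\phi\cdot j\ge-\frac{\mathcal I}{\log(1/\eps)} .
\]
Letting $\eps\to0$, we get $\int\phi_{t_2}\ge\int\phi_{t_1}$. Since $\int u_t$ is constant, $\int(u_t-\phi_t)$ is nonincreasing outside a null set of times.

It remains to look at small times. Let $\eps_t=(\int h(u_0)-\int h(u_t))_+$. By weak continuity of $u$ and convexity of $h$, $\eps_t\to0$ as $t\to0$. For regular $t>0$, apply Lemma \ref{lem:loceq} with $g=A_0$ and $J=1$, using the first part of Lemma \ref{lem:entropy}. It gives
\[
\int(u_t-\phi_t)^n=\int(u_t^n-a_t)\le C\sqrt{\eps_t}\longrightarrow0 .
\]
As $u-\phi\ge0$, the lemma follows.
\end{proof}

\subsubsection{Conclusion}
By Lemmas \ref{lem:fick} and \ref{lem:allfluid}, $u$ satisfies Definition \ref{def:sol}. Here we use that $j=0$ on $\{u=0\}$, where $\Pi_{t,x}$ is concentrated on the configuration with no vacancies.

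For almost every $t<t_0$ we have $\omega(u_t)\One_{a_t=0}=0$. So \eqref{eq:entreg} and Lemma \ref{lem:dyn}(1) give
\[
\lim_NN^{-d}H(Q_{t_0})\le\int h(u_t).
\]
Let $t\uparrow t_0$. By the strong continuity in Theorem \ref{thm:unique}, the right side tends to $\int h(u_{t_0})$. Lemma \ref{lem:loceq} with $\eps=0$ now shows that $Q_{t_0}$ is in local equilibrium with profile $u_{t_0}$. This completes the proof of Theorem \ref{thm:hydro}. \qed

\section{Questions}
\begin{itemize}
\item The proof of Theorem \ref{thm:hydro} uses compactness and gives no rate. Can it be made quantitative, as in \cite{FGW} for nondegenerate rates?
\item What is the limit when part of the initial configuration is blocked? We expect a blocked region with vacancies to melt at once if it touches a fluid region of positive vacancy density.
\item The convergence of equilibrium fluctuations, also conjectured in \cite{Sh}, is not treated here. Theorem \ref{thm:forms} should be the main ingredient.
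\item When $\Omega_k=\Omega_k^*$, is the spectral gap asymptotic to $4\pi^2L^{-2}\min_{v\in\Z^d\setminus\{0\}}v\cdot D(q)v$? Which assumptions near the boundary extend Theorem \ref{thm:gap} to a box?
\item Does Theorem \ref{thm:hydro} hold for cooperative models such as the Kob--Andersen model?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AL} H. W. Alt and S. Luckhaus, Quasilinear elliptic-parabolic differential equations, \emph{Math. Z.} 183 (1983).
\bibitem{BT} L. Bertini and C. Toninelli, Exclusion processes with degenerate rates: convergence to equilibrium and tagged particle, \emph{J. Stat. Phys.} 117 (2004).
\bibitem{BCSS} O. Blondel, C. Canc\`es, M. Sasada and M. Simon, Convergence of a degenerate microscopic dynamics to the porous medium equation, arXiv:1802.05912.
\bibitem{CP} G.-Q. Chen and B. Perthame, Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).
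\bibitem{DS} P. Diaconis and M. Shahshahani, Time to reach stationarity in the Bernoulli--Laplace diffusion model, \emph{SIAM J. Math. Anal.} 18 (1987).
\bibitem{Fr} J. Fritz, On the diffusive nature of entropy flow in infinite systems, \emph{Comm. Math. Phys.} 133 (1990).
\bibitem{FGW} T. Funaki, C. Gu and H. Wang, Quantitative homogenization and hydrodynamic limit of nongradient exclusion process, \emph{Comm. Pure Appl. Math.} 79 (2026).
\bibitem{FUY} T. Funaki, K. Uchiyama and H.-T. Yau, Hydrodynamic limit for lattice gas reversible under Bernoulli measures, in \emph{Nonlinear Stochastic PDEs}, Springer, 1996.
\bibitem{GLT} P. Gon\c calves, C. Landim and C. Toninelli, Hydrodynamic limit for a particle system with degenerate rates, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 45 (2009).
\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg, A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 45 (2009).
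\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{HT} I. Hartarsky and C. Toninelli, \emph{Kinetically constrained models}, arXiv:2412.13634.
\bibitem{HS} R. A. Holley and D. W. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, \emph{Comm. Math. Phys.} 55 (1977).
\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{LY} T.-Y. Lee and H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks, \emph{Ann. Probab.} 26 (1998).
\bibitem{Nag} Y. Nagahata, Lower bound estimate of the spectral gap for simple exclusion process with degenerate rates, \emph{Electron. J. Probab.} 17 (2012).
\bibitem{Q} J. Quastel, Diffusion of color in the simple exclusion process, \emph{Comm. Pure Appl. Math.} 45 (1992).
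\bibitem{ShKA} A. Shapira, Hydrodynamic limit of the Kob--Andersen model, arXiv:2003.08495.
\bibitem{Sh} A. Shapira, Noncooperative models of kinetically constrained lattice gases, arXiv:2301.13559.
\bibitem{ShT} A. Shapira, A Thomson-type variational principle for diffusion coefficients, arXiv:2606.04636.
\bibitem{ShU} A. Shapira, Universality in dimension 1 of kinetically constrained lattice gases, arXiv:2608.13208.
\bibitem{V} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, 1993.
\end{thebibliography}

\end{document}
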